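# A short proof of the second selection theorem, with a quadratic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $\varepsilon\binom n{d+1}$ simplices spanned by $n$ points in general position in $\mathbb R^d$, we find a point interior to $\Omega_d\big(\varepsilon^{d^2+d+1}n^{d+1}\big)$ of them. This implies Rubin's theorem, whose exponent is $(d^4+d)(d+1)+\delta$. The proof is an elementary argument about cross-ratios of determinants. It uses no topology or semi-algebraic geometry, and the only result it quotes is Matoušek's simplicial partition theorem.

## 1. Introduction

A set in $\mathbb R^d$ is in *general position* if any $d+1$ or fewer of its points are affinely independent. Constants in $O(\cdot)$ and $\Omega(\cdot)$ in our proofs depend only on $d$.

**Theorem 1.** *For every $d\ge2$ there is $c_d>0$ with the following property. Let $P$ be a set of $n\ge d+1$ points in general position in $\mathbb R^d$, and let $0<\varepsilon\le1$. Let $E$ be a family of at least $\varepsilon\binom n{d+1}$ $d$-simplices with vertices in $P$. Then some point lies in the interior of at least*
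$$c_d\,\varepsilon^{d^2+d+1}\binom n{d+1}$$
*simplices of $E$.*

### Previous results

This statement, with some exponent $\beta_d$ in place of $d^2+d+1$, is the second selection theorem.

- Alon, Bárány, Füredi and Kleitman [1] proved it with $\beta_d=(4d+1)^{d+1}$. They built on Bárány, Füredi and Lovász [3] and on the colored Tverberg theorem of Živaljević and Vrećica [18].
- Blagojević, Matschke and Ziegler [5] improved the exponent to $(2d+2)^{d+1}$.
- Rubin [14, Theorem 1.4] obtained $\beta_d=(d^4+d)(d+1)+\delta$ for every $\delta>0$. To my knowledge, this is the best previous bound in general dimension, and no simpler proof of it has appeared.
- In the plane, exponent $3$ is known up to factors polylogarithmic in $n$ [2, 6, 12]. We do not improve on that.

Rubin partitions $P$ into $r$ cells. He shows that for all but $O(r^{d+1-1/(d^4+d)})$ families of $d+1$ cells, the simplices with one vertex in each cell have a common point. This estimate is the hard part of his proof. It uses common tangents of convex bodies, quantifier elimination, Karasev's topological selection theorem [7], and a semi-algebraic Turán theorem. The last of these rests in turn on multilevel polynomial partitions and Haussler's packing lemma. The semi-algebraic tools were developed further in [15, 17].

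### What is new

We keep Rubin's outline: partition, discard the bad families of cells, and apply the pigeonhole principle. We replace the hard part by two observations.

1. In almost every family of $d+1$ cells, all cross-ratios of determinants are close to $1$. This is a fact about intervals on a line (Lemma 2).
2. On such a family, the determinant is nearly a product of linear forms. This forces a common point (Lemma 3).

None of the tools listed above is needed, nor is Rubin's final recursion on $\varepsilon$. The number of bad families drops to $O(r^{d+1-1/d})$, which gives the quadratic exponent. This answers the first open problem in [14, §5.3], which asks for a more explicit and efficient proof of the key estimate without topological or real-algebraic machinery.

Since $d^2+d+1<(d^4+d)(d+1)$, Theorem 1 contains Rubin's theorem for every $d\ge2$.

## 2. Good families

Put $k=d+1$. Identify $\mathbb R^d$ with the vectors in $\mathbb R^k$ whose last coordinate is $1$, so that any $k$ points have a determinant. Fix a positive integer $L=L(d)$ so large that
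$$\eta:=(1+1/L)^{k(k-1)}-1<(2k)^{-2k}.$$

**Definition.** A family of nonempty finite sets $V_1,\dots,V_k\subset\mathbb R^d$ is *good* if the following two conditions hold.

**(a)** The determinants $\det(v_1,\dots,v_k)$ with $v_j\in V_j$ are all nonzero and have the same sign.

**(b)** Whenever $i\ne j$, $\;p,p'\in V_i$, $\;q,q'\in V_j$, and $F$ is a list of one point from each of the other $d-1$ sets,
$$\frac{\det(p,q,F)\,\det(p',q',F)}{\det(p',q,F)\,\det(p,q',F)}\le(1+1/L)^2. \tag{1}$$

We call the left side of (1) a *cross-ratio*. Exchanging $p$ and $p'$ inverts it, so in a good family it is also at least $(1+1/L)^{-2}$. Goodness does not depend on the order of the sets.

## 3. Almost all families are good

**Lemma 2.** *Let $V_1,\dots,V_r\subset\mathbb R^d$ be disjoint nonempty sets of at most $b$ points each, whose union is in general position. Suppose that every hyperplane meets at most $h$ of the polytopes $\operatorname{conv}V_i$. Then all but at most $(2L+3)\,b^{d-1}hr^d$ of the $k$-element subfamilies of $\{V_1,\dots,V_r\}$ are good.*

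*Proof.* Fix a list $F$ of $d-1$ distinct points of $\bigcup V_i$. The form $\det(p,q,F)$ is a nonzero alternating bilinear form on the two-dimensional space $\mathbb R^k/\operatorname{span}F$. So it equals $f(p)g(q)-g(p)f(q)$ for two independent linear forms $f,g$ vanishing on $F$. With $t=f/g$, we have
$$\det(p,q,F)=g(p)\,g(q)\,\big(t(p)-t(q)\big)\qquad\text{whenever } g(p)g(q)\ne0. \tag{2}$$

Call an index $i$ *exceptional* if $\operatorname{conv}V_i$ meets the hyperplane $\{g=0\}$. There are at most $h$ such indices. For every other $i$, the set $I_i=t(\operatorname{conv}V_i)$ is a compact interval, whose length we denote by $|I_i|$. Each real number $\tau$ lies in at most $h$ of these intervals, because $\{f=\tau g\}$ is a hyperplane.

Call a pair $\{i,j\}$ *$F$-close* if one of its indices is exceptional, or if
$$\operatorname{dist}(I_i,I_j)\le L\min(|I_i|,|I_j|).$$
Suppose $I_i=[\alpha,\alpha+\ell]$. Every closed interval of length at least $\ell$ within distance $L\ell$ of $I_i$ contains one of the numbers $\alpha+m\ell$, where $m=-L,\dots,L+1$. So at most $(2L+2)h$ of our intervals are of this kind. Charge each close pair to an exceptional index, if it has one, and otherwise to its shorter interval. This shows that at most $(2L+3)hr$ pairs are $F$-close.

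Now suppose that $\{i,j\}$ is not $F$-close, with $|I_i|\le|I_j|$. The two intervals are disjoint, and $g$ has constant sign on each of $V_i$ and $V_j$. By (2), $\det(p,q,F)$ has constant sign for $p\in V_i$ and $q\in V_j$. Also by (2), the cross-ratio in (1) equals
$$\frac{t(p)-t(q)}{t(p')-t(q)}\cdot\frac{t(p')-t(q')}{t(p)-t(q')}.$$
Each factor is positive and at most $1+|I_i|/\operatorname{dist}(I_i,I_j)\le1+1/L$. Hence (1), which is symmetric in the roles of $i$ and $j$, holds.

Finally, consider a subfamily that is not good. Its determinants are nonzero by general position. So either changing a single point reverses the sign of some determinant, or some instance of (1) fails. In both cases the subfamily consists of an $F$-close pair together with the $d-1$ sets containing the points of $F$, for some $F$. There are at most $(br)^{d-1}$ choices of $F$, and the bound follows. ∎

## 4. The simplices of a good family have a common point

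**Lemma 3.** *If $V_1,\dots,V_k$ is a good family, then some point lies in the interior of every simplex $\operatorname{conv}(q_1,\dots,q_k)$ with $q_j\in\operatorname{conv}V_j$.*

*Proof.* Fix points $a_j\in V_j$, and put
$$D(v_1,\dots,v_k)=\frac{\det(v_1,\dots,v_k)}{\det(a_1,\dots,a_k)},\qquad \lambda_j(v)=D(a_1,\dots,a_{j-1},v,a_{j+1},\dots,a_k).$$
Let $\operatorname{cone}V_j\subset\mathbb R^k$ be the set of nonnegative linear combinations of $V_j$. By (a), the linear form $\lambda_j$ is positive on all nonzero vectors of this cone.

**Step 1: The determinant is nearly a product.** We claim that for all $v_j\in\operatorname{cone}V_j$,
$$\Big|D(v_1,\dots,v_k)-\prod_j\lambda_j(v_j)\Big|\le\eta\prod_j\lambda_j(v_j). \tag{3}$$
By multilinearity and the triangle inequality, it suffices to prove this for $v_j\in V_j$. Write the telescoping product
$$D(v_1,\dots,v_k)=\prod_{j=1}^k\frac{D(v_1,\dots,v_{j-1},v_j,a_{j+1},\dots,a_k)}{D(v_1,\dots,v_{j-1},a_j,a_{j+1},\dots,a_k)}.$$
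In the $j$-th fraction, replace $v_1,\dots,v_{j-1}$ by $a_1,\dots,a_{j-1}$, one at a time. Each replacement multiplies the fraction by a cross-ratio, and the end result is $\lambda_j(v_j)$. There are $\binom k2$ replacements in all. So by (b), the ratio $D(v_1,\dots,v_k)/\prod_j\lambda_j(v_j)$ lies between $(1+\eta)^{-1}$ and $1+\eta$. This proves (3).

**Step 2: The $k$ polytopes $C_i=\operatorname{conv}\bigcup_{j\ne i}V_j$ have no common point.** Suppose that $x$ lies in all of them. Then for each $i$ we can write
$$x=x_{i1}+\dots+x_{ik},\qquad x_{ij}\in\operatorname{cone}V_j,\qquad x_{ii}=0.$$
For any $w_1,\dots,w_k\in[-1,1]$ with sum $0$, the vectors
$$u_j=\sum_i w_i\,x_{ij}\qquad(j=1,\dots,k)$$
sum to zero, and so are linearly dependent.

We normalize the array $(x_{ij})$ without losing this dependence. If column $j$ is entirely zero, reset $x_{ij}=a_j$ for all $i\ne j$. At least one column is untouched, since $x\neq0$, and the $u_j$ of the untouched columns still sum to zero. Next, scale each column by a positive number, so that the numbers $\mu_{ij}=\lambda_j(x_{ij})\ge0$ satisfy $\sum_i\mu_{ij}=1$. We still have $\mu_{jj}=0$, and $D(u_1,\dots,u_k)=0$ for every choice of $w$ as above.

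Expand both $D(u_1,\dots,u_k)$ and $\prod_j\lambda_j(u_j)$ by multilinearity, and apply (3) term by term. This gives
$$\prod_j|\lambda_j(u_j)|=\Big|D(u_1,\dots,u_k)-\prod_j\lambda_j(u_j)\Big|\le\eta\prod_j\sum_i|w_i|\,\mu_{ij}\le\eta. \tag{4}$$

Now choose $\xi_1,\dots,\xi_k$ independently and uniformly in $[0,1]$, and take $w_i=\xi_i-(\xi_1+\dots+\xi_k)/k$. Then
$$\lambda_j(u_j)=\sum_i(\mu_{ij}-1/k)\,\xi_i .$$
The coefficient of $\xi_j$ is $-1/k$. So, once the other variables are fixed, the event $|\lambda_j(u_j)|<(2k)^{-2}$ confines $\xi_j$ to an interval of length $1/(2k)$. With probability at least $1/2$, none of these $k$ events occurs. In that case $\prod_j|\lambda_j(u_j)|\ge(2k)^{-2k}>\eta$, contradicting (4).

**Step 3: The common point.** Let $z$ minimize $\varphi(z)=\max_i\operatorname{dist}(z,C_i)$ over the simplex $\operatorname{conv}(a_1,\dots,a_k)$. By Step 2, $\varphi(z)>0$.

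We claim that $z$ lies in none of the sets $C_j$. Suppose $z\in C_j$, and put $z'=(1-\theta)z+\theta a_j$ with $0<\theta<1$. For $i\ne j$ we have $a_j\in C_i$, so convexity gives $\operatorname{dist}(z',C_i)\le(1-\theta)\varphi(z)$. Also $\operatorname{dist}(z',C_j)\le\theta\|z-a_j\|$. Thus $\varphi(z')<\varphi(z)$ for small $\theta$, a contradiction.

Given $q_j\in\operatorname{conv}V_j$, move each vertex $a_j$ along a segment to $q_j$. By (a) and multilinearity, the moving simplex never degenerates. Its facet opposite the $j$-th vertex always lies in $C_j$, so $z$ is never on its boundary. Since $z$ starts in the simplex, it stays in the interior throughout. ∎

*Credit.* The condition $\bigcap C_i=\emptyset$ is Rubin's notion of a *tight* family, and he proves that it yields a common point. Step 3 reproves this directly. Its first half is a form of the Klee–Berge lemma [4, 8] (see also [9]), and the moving-simplex argument also appears in [14].

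## 5. Proof of Theorem 1

We use the following classical result, which is also Rubin's starting point. A hyperplane *crosses* a set if it meets the set but does not contain it.

**Simplicial partition theorem** (Matoušek [10]). *Let $P$ be a set of $n$ points in $\mathbb R^d$, $d\ge2$, and let $s$ be an integer with $2\le s<n$. There is a partition $P=P_1\cup\dots\cup P_r$ with $s\le|P_i|<2s$, and there are relatively open simplices $\Delta_i\supset P_i$, such that every hyperplane crosses $O\big((n/s)^{1-1/d}\big)$ of the $\Delta_i$. The simplices may be unbounded or lower-dimensional.*

Put $R=A\varepsilon^{-d}$, where $A=A(d)>2$ is a large constant. If $n<kR$, then $\varepsilon^{dk+1}\binom nk\le(kA)^k$. In this case an interior point of any one simplex of $E$ proves the theorem, provided $c_d\le(kA)^{-k}$.

So assume $n\ge kR$, and apply the partition theorem with $s=\lceil n/R\rceil$. Then
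$$k\le s\le 2n/R<n\qquad\text{and}\qquad R/4\le r\le R.$$

Since $s\ge k$ and $P$ is in general position, each $\Delta_i$ is full-dimensional and open. Hence every hyperplane that meets $\Delta_i$ crosses it. Choose a set $V_i\subset\Delta_i$ of $O(1)$ points whose convex hull contains $P_i$ in its interior. To do so, intersect $\Delta_i$ with a large cube, shrink the resulting polytope slightly, and take its vertices. After a small perturbation, the $V_i$ are disjoint and their union is in general position.

Lemma 2 now applies with $h=O(R^{1-1/d})$. It shows that only $O(R^{k-1/d})$ of the $k$-element subfamilies of $\{V_1,\dots,V_r\}$ are not good.

Discard two kinds of simplices from $E$:

- Those with two vertices in the same part $P_i$. There are $O(sn^{k-1})=O(n^k/R)$ of them.
- Those whose vertices lie in $k$ distinct parts $P_i$ whose sets $V_i$ do not form a good family. There are $O(R^{k-1/d})\cdot(2s)^k=O(n^kR^{-1/d})$ of them.

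In total we discard $O(A^{-1/d}\varepsilon n^k)$ simplices, with an implied constant independent of $A$. Since $\binom nk\ge(n/k)^k$, this is at most $\frac\varepsilon2\binom nk$ when $A$ is large enough.

Each remaining simplex belongs to one of at most $R^k$ good families. So one good family accounts for at least
$$\frac{\varepsilon}{2R^k}\binom nk=\frac1{2A^{k}}\,\varepsilon^{d^2+d+1}\binom n{d+1}$$
simplices of $E$. By Lemma 3, these simplices have a common interior point. ∎

## 6. Two consequences

**Halving hyperplanes.** The following reduction is standard ([3]; [11, Theorem 11.3.3]). If the second selection theorem holds in $\mathbb R^{d-1}$ with exponent $\beta$, then $n$ points in general position in $\mathbb R^d$ span $O(n^{d-1/\beta})$ halving hyperplanes. Theorem 1 therefore gives the next bound.

**Corollary 4.** *For $d\ge3$, any $n$ points in general position in $\mathbb R^d$ span $O\big(n^{d-1/(d^2-d+1)}\big)$ halving hyperplanes.*

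For $d\ge5$ this improves Rubin's bound $O\big(n^{d-1/(d(d-1)^4+d(d-1))+\delta}\big)$ [14]. For $d=4$ it gives $O(n^{4-1/13})$, improving Sharir's $O(n^{4-1/18})$ [16].

**Pach's selection theorem.** Rubin's proof takes a colored selection theorem as an input. Ours yields one, namely Pach's theorem [13], again without topology.

**Corollary 5.** *Let $d\ge 2$, and let $X_1,\dots,X_{d+1}\subset\mathbb R^d$ be disjoint $n$-point sets whose union is in general position. There are subsets $Y_j\subset X_j$ of size $\Omega(n)$ such that all simplices with one vertex in each $Y_j$ have a common interior point.*

*Proof.* Let $R$ be a large constant. If $n<kR$, take singletons. Otherwise, partition each $X_j$ as in Section 5, choosing all the sets $V_i$ jointly in general position, and apply Lemma 2 to all of them together. At least $(R/4)^k$ families use one part from each $X_j$, and only $O(R^{k-1/d})$ of them are not good. So for large $R$ one of them is good, and Lemma 3 applies. ∎
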